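\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CL}{\mathcal{L}}\newcommand{\CM}{\mathcal{M}}\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CV}{\mathcal{V}}\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}\newcommand{\CR}{\mathcal{R}}
\newcommand{\fX}{\mathfrak{X}}\newcommand{\fd}{\mathfrak{d}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}\newcommand{\fm}{\mathfrak{m}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bmu}{\boldsymbol{\mu}}\newcommand{\ov}{\overline}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\End}{\mathrm{End}}\newcommand{\Tr}{\mathrm{Tr}}
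\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\alg}{\mathrm{alg}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Central derivatives of Hecke $L$-functions\\ over varying CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM field of degree $2g$ whose CM types are all Galois conjugate. Let $\mu$ be a self-dual Hecke character over $K$ of weight one and root number $-1$, whose conductor divides a fixed multiple of the relative different. We show that $L'(1/2,\mu)\neq0$ for every such $\mu$ and all but finitely many such $K$ having primes of degree one above two fixed rational primes. The maximal totally real subfield of $K$ is allowed to vary. In particular, the theorem of Miller--Yang on canonical characters of imaginary quadratic fields extends to $100\%$ of the CM fields of each degree, ordered by defining polynomials.

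The $p$-adic Waldspurger formula and the Gross--Zagier formula reduce the problem to a $p$-adic period of a theta function. We prove that the period is non-zero by studying $\ell$-adic monodromy on self-products of a Siegel moduli space in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An $L$-function with root number $-1$ should usually have a simple zero at the centre. For most families, this can be approached only on average. The canonical Hecke characters of imaginary quadratic fields are an exception. Montgomery--Rohrlich \cite{MR} proved that the central value is non-zero when the root number is $+1$, and Miller--Yang \cite{MiY} proved that the central derivative is non-zero when it is $-1$. Together these results determine the ranks of the $\BQ$-curves of Gross \cite{Gr}.

This article concerns the case of root number $-1$ over CM fields of higher degree. We fix the degree and let the whole field vary, including its maximal totally real subfield.

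Let $K$ be a CM field of degree $2g$ with maximal totally real subfield $F$. Let $\eta$ be the quadratic character of $K/F$ and $\fd_{K/F}$ the relative different. A unitary Hecke character $\mu$ over $K$ is \emph{self-dual} if $\mu|_{\BA_F^\times}=\eta$. It has \emph{weight one} if
$$\mu_\infty(z)=\prod_{\sigma\in\Phi}\big(\sigma z/|\sigma z|\big)^{-1}$$
for some CM type $\Phi$. For a positive integer $M$, let $\fX^-_{K,M}$ be the set of Hecke characters $\mu$ over $K$ such that
\begin{itemize}
\item[(C1)] $\mu$ is self-dual of weight one,
\item[(C2)] the conductor of $\mu$ divides $M\fd_{K/F}$, and
\item[(C3)] the root number $\epsilon(\mu)$ is $-1$.
\end{itemize}
For suitable $M$, the first two conditions cover Rohrlich's canonical characters \cite{Ro2} and their self-dual finite order twists of bounded conductor.

We call $K$ \emph{primitive} if it has no proper CM subfield, and \emph{generic} if its $2^g$ CM types are Galois conjugate. A generic field is primitive, since the types induced from a subfield form a Galois stable set. All non-biquadratic quartic CM fields are generic, as are all CM fields with Galois group $\{\pm1\}^g\rtimes S_g$. The theorem of Miller--Yang leads to the following.

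\begin{que}\label{Q}
Fix $g$ and $M$. Is $L'(1/2,\mu)\ne0$ for all $\mu\in\fX^-_{K,M}$ and all but finitely many generic CM fields $K$ of degree $2g$?
\end{que}

We answer this affirmatively under a splitting condition of Linnik type.

\begin{thm}\label{main}
Let $g$ and $M$ be positive integers, and let $p\neq\ell$ be odd primes not dividing $M$. For all but finitely many generic CM fields $K$ of degree $2g$ which embed in $\BQ_p$ and in $\BQ_\ell$, we have
$$L'(1/2,\mu)\neq0\qquad\text{for every }\mu\in\fX^-_{K,M}.$$
\end{thm}

The splitting condition disappears in a density statement. Let $P_g(X)$ be the set of monic $f\in\BZ[x]$ of degree $g$ with all roots in the interval $(0,X)$. Put $K_f=\BQ[x]/(f(-x^2))$.

\begin{cor}\label{density}
Fix $g$ and $M$. The proportion of $f\in P_g(X)$ for which $K_f$ is a CM field and $L'(1/2,\mu)\ne0$ for every $\mu\in\fX^-_{K_f,M}$ tends to $1$ as $X\to\infty$.
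\end{cor}

The character $\mu$ gives a Hilbert newform of parallel weight two and trivial central character. Let $A_\mu/F$ be the associated simple abelian variety of $\mathrm{GL}_2$-type. It acquires complex multiplication over $K$.

\begin{cor}\label{rank}
Let $K$ satisfy the conclusion of Theorem \ref{main}, and let $\mu\in\fX^-_{K,M}$. Suppose that $g$ is odd, or that $\mu_v^2\neq1$ at some finite place $v$ of $F$ which does not split in $K$. Then $A_\mu(F)$ has rank $\dim A_\mu$, and the Tate--Shafarevich group of $A_\mu/F$ is finite.
\end{cor}

For fields which are only primitive, we obtain an unbounded number of simple zeros among unramified twists.

\begin{thm}\label{growth}
Let $g,M,p,\ell$ be as in Theorem \ref{main}, and let $r\geq1$. For all but finitely many primitive CM fields $K$ of degree $2g$ which embed in $\BQ_p$ and in $\BQ_\ell$, every $\mu\in\fX^-_{K,M}$ has at least $r$ twists by characters of the relative class group of $K/F$ whose $L$-functions have a simple zero at $s=1/2$.
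\end{thm}

\begin{remark}
(1). No relation between the discriminant of $F$ and that of $K/F$ is assumed. For instance, $K/F$ may be unramified at every finite place.

(2). The exceptional sets depend on $p$ and $\ell$, and the proof does not bound them effectively. Question \ref{Q} remains open without the splitting condition.
\end{remark}

Rodriguez Villegas--Yang \cite{RY} expressed central values over CM fields in terms of theta functions. For fixed $F$, Masri--Yang \cite{MaY} combined this formula with equidistribution on a Hilbert modular variety to prove non-vanishing of central values. The work closest to ours is that of L.~Yang \cite{YL}, which treats central derivatives by spectral reciprocity. For fixed $F$, it bounds the number of canonical characters with $L'(1/2,\mu)\neq0$ from below by a power of the relative discriminant, with exponent at most $1/12$. The constants depend on $F$, and individual characters are not determined. Any one field $F$ accounts for a proportion zero of the family in Corollary \ref{density} when $g>1$. We know of no earlier non-vanishing result for these derivatives in which $F$ varies.

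Here is an outline of the proof. The derivative is governed by a Heegner point on a Shimura curve over $F$, and this curve varies with $K$. We therefore look for a quantity which detects the Heegner point and lives on a fixed moduli space.

Central values with root number $+1$ are essentially squares of class group sums of derivatives $\partial^m\theta(0)$, $m\geq0$, where $\theta$ is a theta function on a CM abelian variety of dimension $g$. Root number $-1$ corresponds formally to $m=-1$. At a prime of degree one above $p$, the operator $\partial^{-1}$ has a $p$-adic meaning, and we get a period $J_\mu$. We show that $J_\mu\neq0$ forces a simple zero for all Galois conjugates of $\mu$. This uses the formulae of Liu--Zhang--Zhang \cite{LZZ} and Yuan--Zhang--Zhang \cite{YZZ}, together with the factorisation by which Bertolini--Darmon--Prasanna \cite{BDP} recover Rubin's formula \cite{Ru}; see also \cite{BD}.

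Following Rohrlich \cite{Ro1}, we show that the conjugates of $\mu$ include its twists by a subgroup of bounded index in the dual of a class group. If $L'(1/2,\mu)=0$, Fourier inversion then gives a relation of bounded length among values of $\partial^{-1}\theta$ at CM points. The method of studying such relations on the Zariski closure in a self-product, as the CM field varies, is due to Burungale--Hida \cite{BH} and Burungale--Tian \cite{BT}. They work over a fixed $F$ and apply the Andr\'e--Oort conjecture.

Our function $\partial^{-1}\theta$ becomes algebraic on reduction modulo $p$, so we take the closure in characteristic $p$. It is stable under a Hecke operator at $\ell$. As in work of Chai \cite{Ch}, Hida \cite{Hi} and Edixhoven--Richard \cite{ER}, we combine Hecke stability with monodromy. We only need to find one unipotent element in the monodromy group. It turns the relation into a linear dependence among theta functions on torsion points, which we exclude by a result in the spirit of Sinnott \cite{Si} and Finis \cite{Fi}.

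The geometry in characteristic $p$ occupies \S2. The period $J_\mu$ is constructed in \S3 and related to Heegner points in \S4. The results above are proved in \S5.

\section*{Notation}

Fix an isomorphism $\BC\simeq\BC_p$. Let $\CO$ be the valuation ring of $\BC_p$, $\BF$ its residue field, and $|\cdot|_p$ the absolute value. The group scheme of $n$-th roots of unity is $\bmu_n$. All $L$-functions omit their archimedean factors and have centre $1/2$. Line bundles on abelian schemes are rigidified at the origin.

Let $T$ be the $\BQ$-torus $\ker N_{K/F}$, with local components $T_v$ at the places $v$ of $F$. Let $T^\circ$ be the maximal compact subgroup of $T(\BA_f)$, and put
$$C_K=T(\BQ)\backslash T(\BA_f)/T^\circ .$$
By weak approximation, each class has a representative which is trivial at any given finite set of primes. For a character $\chi$ of $T(\BQ)\backslash T(\BA)$, put $\tilde\chi(x)=\chi(x/\bar x)$ on $\BA_K^\times$.

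\section{Theta functions modulo $p$}

This section rules out certain relations among theta functions at reductions of CM points.

\subsection{Linear independence}\label{ss:ind}

We first recall the Heisenberg operators of \cite{Mu}. Let $B$ be an abelian scheme over a base on which $2\ell$ is invertible, and $\CL$ a symmetric line bundle. Put
$$\Gamma(\CL)=\varinjlim_n H^0(B,[\ell^n]^*\CL).$$
This space has an involution $[-1]^*$ and an evaluation map at the origin. For $w\in V_\ell B$, let $w_n\in B[\ell^\infty]$ be the image of $\ell^{-n}w$. For large $n$, the point $w_n$ has a unique symmetric lift of odd order to the theta group of $[\ell^n]^*\CL$. These lifts define operators $U_w$ on $\Gamma(\CL)$ with
$$U_wU_{w'}=\psi(w,w')\,U_{w+w'},$$
where $\psi$ is the square root of the commutator pairing. They are compatible with tensor products, pull-backs and base change. If $w\in T_\ell B$, then $U_w$ fixes $H^0(B,\CL)$. For a section $\sigma$ of $[\ell^n]^*\CL$ over a field, $(U_w\sigma)(0)=0$ if and only if $\sigma(w_n)=0$.

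\begin{prop}\label{indep}
For $1\le i\le r$, let $B_i$ be a simple abelian variety over an algebraically closed field of characteristic $p$, with a symmetric ample line bundle $\CL_i$. Let $\sigma_i\in\Gamma(\CL_i)$ and $w^{(i)}\in V_\ell B_i$ be non-zero. Suppose that the function
$$y\longmapsto\sum_{i=1}^r(U_{yw^{(i)}}\sigma_i)(0)$$
on $\BQ_\ell$ has compact support. Then for some $i\neq j$ there is a quasi-isogeny $B_i\to B_j$ respecting the polarisations.
\end{prop}

\begin{proof}
Put $w=(w^{(i)})_i$. Let $B\subset\prod B_i$ be the Zariski closure of the image of $\BQ_\ell w$ in the $\ell$-power torsion. It is an abelian subvariety because $\BQ_\ell$ is divisible, and it surjects onto each $B_i$ because $B_i$ is simple. Pull back all bundles and sections to $B$.

For a section $\sigma$, write $\vartheta_\sigma(y)=(U_{yw}\sigma)(0)$. Then $\vartheta_{\sigma\sigma'}=\vartheta_\sigma\vartheta_{\sigma'}$, and $U_{y_0w}$ translates $\vartheta_\sigma$ by $y_0$. If $\sigma\neq0$, then $\vartheta_\sigma$ does not have compact support, since a dense subset of $B$ remains dense after finitely many points are removed.

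Consider all relations of the form
$$\sum_{i\in I}\vartheta_{\sigma'_i}\ \text{ has compact support},\qquad 0\neq\sigma_i'\in\Gamma(\CL_i\otimes\CN),$$
with $I$ non-empty and $\CN$ a symmetric line bundle on $B$. Choose one with $|I|$ minimal. Then $|I|\geq2$. Fix $j\in I$ and let $U=U_{y_0w}$. The sections
$$\sigma_i'\cdot U\sigma_j'-U\sigma_i'\cdot\sigma_j'\in\Gamma(\CL_i\otimes\CL_j\otimes\CN^2),\qquad i\in I\smallsetminus\{j\},$$
satisfy a shorter relation, so they all vanish.

Take $i\in I\smallsetminus\{j\}$, and represent $\sigma_i'$ and $\sigma_j'$ at a common level $n$. As $y_0$ is arbitrary, the divisor of $\sigma_i'/\sigma_j'$ is invariant under a dense set of translations. It is therefore zero, and $[\ell^n]^*\CL_i\simeq[\ell^n]^*\CL_j$ on $B$. Thus the polarisations of $B_i$ and $B_j$ pull back to the same homomorphism $B\to B^\vee$. The projections to $B_i$ and $B_j$ then have the same reduced connected kernel, and the induced quasi-isogeny respects the polarisations.
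\end{proof}

\subsection{Restriction to $\bmu_{p^n}$}\label{ss:res}

The next construction is a form of the theory of $p$-adic theta functions (cf.\ \cite{No}, \cite{BK}). Let $A$ be an abelian scheme over a base on which $p$ is nilpotent. Let $\CM$ be a symmetric ample line bundle of degree prime to $p$, and $j:\bmu_{p^n}\hookrightarrow A$ a closed immersion of group schemes.

Let $\varpi:A'\to A$ be the pull-back of $(A/\bmu_{p^n})^\vee\to A^\vee$ along the polarisation. It is an \'etale isogeny with kernel $\BZ/p^n$, so $j$ lifts uniquely to $A'$. The $p$-primary part of the kernel of the polarisation of $\varpi^*\CM$ is $\bmu_{p^n}\times\ker\varpi$. Both factors are isotropic, so the commutator pairing puts them in perfect duality.

The lifts of $\bmu_{p^n}$ to the theta group of $\varpi^*\CM$ form a torsor under $\BZ/p^n$. Since $p$ is odd, exactly one is symmetric. Transporting the rigidification by this lift trivialises $j^*\CM$. By uniqueness, the trivialisation is compatible with change of $n$, base change and isogenies of degree prime to $p$.

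The lift also acts on $\Gamma(\varpi^*\CM)$ and commutes with the $U_w$. For $s\in\Gamma(\CM)$, let $\varpi^*s=\sum_{a\in\BZ/p^n}s_a$ be the weight decomposition. For $s\in H^0(A,\CM)$, with $X$ the coordinate of $\bmu_{p^n}$, we have
\begin{equation}\label{expansion}
j^*s=\sum_a s_a(0)X^a .
\end{equation}
When $n=1$ and $\nu\in\{0,-1\}$, put
$$\sigma_\nu(s)=\sum_{a\in\BF_p^\times}a^\nu s_a,\qquad\bar\lambda_\nu(s)=\sigma_\nu(s)(0)$$
over any base of characteristic $p$.

\begin{lem}\label{weights}
Over an algebraically closed field of characteristic $p$, let $0\neq s\in H^0(A,\CM)$. Then $\sigma_\nu(s)\neq0$ and
$$\bar\lambda_\nu(U_ws)=(U_w\sigma_\nu(s))(0)\qquad(w\in V_\ell A=V_\ell A').$$
If $s$ is odd, then $\sigma_{-1}(s)$ is even.
\end{lem}

\begin{proof}
The group $\ker\varpi$ fixes $\varpi^*s$ and permutes the weight spaces transitively. Hence all $s_a$ are non-zero, and they are linearly independent. The operators $U_w$ preserve the weights, while $[-1]^*$ changes their sign.
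\end{proof}

\subsection{CM points}\label{ss:cm}

Fix an even integer $N$ prime to $p\ell$. On a principally polarised abelian scheme, let $\CM$ be the pull-back under $[N]$ of a symmetric line bundle defining the polarisation. Such a bundle exists \'etale locally, and $\CM$ is independent of its choice.

Let $\CY/\BF$ be the moduli scheme of principally polarised abelian varieties $A$ of dimension $g$ with an embedding $\bmu_p\hookrightarrow A$ and a basis of $T_\ell A$ which is symplectic for $\CM$. We denote the first hyperbolic pair of the basis by $(e,f)$. The scheme $\CY$ is a profinite \'etale Galois cover of the scheme $Y$ of finite type which remembers the basis only modulo $\ell$. The group $\mathrm{Sp}_{2g}(\BQ_\ell)$ acts on $\CY$ through $\ell$-power quasi-isogenies.

Let $\CR\subset\CY^r$ be the set of points $(A_i)_i$ at which there are odd sections $s_i\in H^0(A_i,\CM)$, not all zero, with
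\begin{equation}\label{relation}
\sum_{i=1}^r\ \sum_{y\in\ell^{-n}\BZ_\ell/\BZ_\ell}\bar\lambda_{-1}(U_{ye}s_i)=0\qquad\text{for all }n\geq1.
\end{equation}
The left sides are linear forms on a vector bundle over $\CY^r$. So $\CR$ is defined by the vanishing of determinants, and is closed.

Let $K$ be a CM field of degree $2g$ and $\delta\in K^\times$ with $\bar\delta=-\delta$. There is a unique CM type $\Psi=\Psi_\delta$ for which
$$\langle x,y\rangle=\Tr_{K/\BQ}(\delta x\bar y)$$
is the imaginary part of a positive definite hermitian form $H$ on $K_\BR=\BC^\Psi$.

\begin{defn}
A CM datum consists of a primitive CM field $K$ of degree $2g$, an element $\delta$ as above, and
\begin{itemize}
\item[(i)] an embedding $\tau\in\Psi$ with $\tau(K)\subset\BQ_p$,
\item[(ii)] a place $v_0$ of $F$, split in $K$, with $F_{v_0}=\BQ_\ell$, and
\item[(iii)] a self-dual $\BZ$-lattice $\Lambda\subset K$ such that $\Lambda_p$ and $\Lambda_\ell$ are stable under $\CO_K$.
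\end{itemize}
\end{defn}

For $d\in T(\BA_f^p)$, let $A_d=K_\BR/Nd\Lambda$, principally polarised by $N^{-2}\langle\,,\rangle$. Its bundle $\CM$ is the Appell--Humbert bundle with form $H$ and trivial semicharacter. By CM theory, $A_d$ extends to an abelian scheme over $\CO$. Let $\bar A_d$ be the special fibre.

Let $\fP$ be the prime of $K$ induced by $\tau$. The $p$-divisible group $A_d[\fP^\infty]$ has height one, and its Lie algebra is the $\tau$-line. It is independent of $d$, and we fix an isomorphism $j:\bmu_{p^\infty}\simeq A_d[\fP^\infty]$.

We have
\begin{equation}\label{endo}
\End^0(\bar A_d)=K .
\end{equation}
Indeed, Frobenius lies in $K$. Since the $p$-rank is positive, none of its powers is totally real, so each power generates $K$. Every endomorphism thus commutes with $K$, and hence lies in $K$.

Choose a symplectic basis of $\Lambda_\ell$ in which $e$ and $f$ span the two factors of $K_{v_0}$. Let $h\in T_{v_0}$ be given by $he=\ell^{-1}e$ and $hf=\ell f$. For $d_1,\dots,d_r\in T(\BA_f^{p\ell})$ and $m\in\BZ$, let
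$$x_m=(\bar A_{d_ih^m})_{1\le i\le r}\in\CY^r(\BF),$$
with the embedding $j$ and the translate of the basis by $h^m$. Regard $h$ also as a diagonal matrix acting on all factors of $\CY^r$. This matrix does not depend on the datum, and $x_m=x_0h^m$.

The $x_m$ have finite image in $Y^r$. For a suitable power of $h$ differs from an element of $T(\BQ)$ by an element of any prescribed open subgroup of $T^\circ$.

We say that $d_1,\dots,d_r$ are \emph{$n$-separated} if $n\alpha d_i/d_j$ is non-integral for all $i\neq j$ and $\alpha\in T(\BQ)$. This depends only on their classes in $C_K$.

\subsection{Monodromy}

The geometric input for the non-vanishing is the following theorem.

\begin{thm}\label{geom}
Given $g,p,\ell,N,r$, there are an integer $n_0$ and a finite set of fields with the following property. For every CM datum whose field is outside this set, and all $n_0$-separated $d_1,\dots,d_r\in T(\BA_f^{p\ell})$, some $x_m$ lies outside $\CR$.
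\end{thm}

\begin{proof}
Suppose not. Then there are CM data with pairwise non-isomorphic fields $K_n$, and $n!$-separated tuples, all of whose points $x_m$ lie in $\CR$. Let $\CZ\subset\CR$ be the closure of the set of all these points. It is stable under $h^{\pm1}$. Its image $Z$ in $Y^r$ is the closure of their images, since $\CY^r\to Y^r$ is a closed map. By \eqref{endo}, we have $\dim Z>0$.

Choose $z\in\CZ$ above the generic point of a component $Z_0$ of maximal dimension. Let $A_1,\dots,A_r$ be the abelian varieties at a geometric point over $z$. Each $K_n$ contributes finitely many points to $Z$. Hence every non-empty open subset of $Z_0$ contains points belonging to infinitely many $K_n$. Any finite set of homomorphisms among the $A_i$ spreads out, and so specialises at such points.

\smallskip
\noindent\emph{Endomorphisms.} By \eqref{endo}, the algebra $F_i=\End^0(A_i)$ embeds in infinitely many $K_n$, compatibly with the Rosati involutions. These fields are primitive. Thus $F_i$ is a totally real field with trivial Rosati involution. In particular $A_i$ is simple.

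For $i\neq j$, no quasi-isogeny $u:A_i\to A_j$ respects the polarisations. To see this, suppose that $cu$ is an isogeny, with $c\geq1$ an integer, and specialise at a point belonging to $K_n$ with $n\geq c$. By \eqref{endo}, $u$ becomes multiplication by some $\alpha\in K_n$, and $\alpha\bar\alpha=1$. At each prime other than $p$, the element $c\alpha d_i/d_j$ preserves a lattice, and so is integral. It is integral at $p$ too, since a prime-to-$p$ multiple of $c\alpha$ is an endomorphism. This contradicts the separation.

\smallskip
\noindent\emph{The monodromy algebra.} Put $V_i=V_\ell A_i$ and $\fg=\bigoplus\mathfrak{sp}(V_i)$. The residue field of $z$ is Galois over $\BF(Z_0)$, with group a closed subgroup $\Gamma\subset\mathrm{Sp}_{2g}(\BZ_\ell)^r$. Let $\fm\subset\fg$ be its Lie algebra.

Descend $Z_0$ to a finite field, and let $\fh$ be the Lie algebra of the arithmetic monodromy. Then $[\fh,\fh]\subset\fm\subset\fh\cap\fg$. Zarhin \cite{Za} proved semisimplicity and the Tate conjecture for homomorphisms over finitely generated fields of odd characteristic. So $\fh$ is reductive, and its commutant on $V_i$ is $F_i\otimes\BQ_\ell$.

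A central element of $\fh$ is therefore self-adjoint. It is also an infinitesimal similitude with the same multiplier on every $V_i$, so it is a scalar. It follows that $\fm=[\fh,\fh]$ is semisimple with commutant $F_i\otimes\BQ_\ell$ on $V_i$. This commutant consists of self-adjoint operators, which has two consequences:
\begin{itemize}
\item[(a)] every $\fm$-submodule of $V_i$ is non-degenerate;
\item[(b)] the centraliser of $\fm$ in $\fg$ is zero, so $\fm$ is its own normaliser.
\end{itemize}

Let $D\in\fg$ act on each $V_i$ by $e\mapsto e$, $f\mapsto-f$, and by zero on the other basis vectors. We claim that $D\in\fm$.

The residue field of $zh^m\in\CZ$ has the same transcendence degree as that of $z$. So $zh^m$ lies above the generic point of a component of $Z$. Its monodromy algebra is $\Ad(h^{-m})\fm$. As $Z$ has finitely many components, these algebras fall into finitely many conjugacy classes under the compact group $\mathrm{Sp}_{2g}(\BZ_\ell)^r$.

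Let $\omega\in\bigwedge^{\dim\fm}\fg$ span the top exterior power of $\fm$. The trace form induces an invariant quadratic form on this space, which is non-zero at $\omega$ because $\fm$ is semisimple. The vectors $\Ad(h^{-m})\omega$ all have this same non-zero value, and the lines they span lie in finitely many orbits of a compact group. Hence they form a bounded set. The eigenvalues of $h$ are powers of $\ell$, and $m$ ranges over $\BZ$. Thus $\omega$ has weight zero for $D$. So $D$ normalises $\fm$, and the claim follows from (b).

\smallskip
\noindent\emph{A unipotent element.} Since $z\in\CR$, there are odd sections $s_i$ over its residue field satisfying \eqref{relation}, with $s_1\neq0$ say. Grade $\fg$ by the eigenvalues of $\mathrm{ad}\,D$. The piece $\fg_{-2}$ is spanned by the operators $E_i\in\mathfrak{sp}(V_i)$ which send $e$ to $f$ and kill the other basis vectors.

Let $\fm'$ be the image of $\fm$ in $\mathfrak{sp}(V_1)$, and suppose that $\fm'_{-2}=0$. Then any $P,Q\in\fm'_{-1}$ commute. So $\langle PQe,e\rangle=-\langle Qe,Pe\rangle$ is both symmetric and alternating in $P,Q$. As $PQe$ is a multiple of $f$, it vanishes. The submodule generated by $e$ is then $\BQ_\ell e+\fm'_{-1}e$. It is orthogonal to $e$, contrary to (a).

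Hence $\fm$ contains an element $E=\sum a_iE_i$ with $a_1\neq0$. From now on, consider only those $i$ with $s_i\neq0$. After scaling $E$, their $a_i$ lie in $\BZ_\ell$ and one of them is $1$.

\smallskip
\noindent\emph{The contradiction.} Put $\vartheta_i(y)=\bar\lambda_{-1}(U_{ye}s_i)$. By Lemma \ref{weights}, this is an even function on $\BQ_\ell/\BZ_\ell$.

The $s_i$ are fixed by an open subgroup of $\Gamma$. For large $n$, this subgroup contains $\exp(bE)$ for all $b\in\ell^n\BZ_\ell$. Applying this field automorphism to \eqref{relation} replaces $e$ by $e+a_ibf$ in the $i$-th term. Write $\psi(ye,y'f)=\psi_0(yy')$, where $\psi_0$ is a character of $\BQ_\ell$ with kernel $\BZ_\ell$. Since $U_{ya_ibf}$ fixes $s_i$ for $y\in\ell^{-n}\BZ_\ell$, we obtain
$$\sum_i\ \sum_{y\in\ell^{-n}\BZ_\ell/\BZ_\ell}\psi_0(-a_iby^2)\,\vartheta_i(y)=0\qquad(b\in\ell^n\BZ_\ell).$$

Let $y_0$ have valuation $-n$. By independence of characters in $b$, the sum of $\vartheta_i(y)$ over the pairs $(i,y)$ with $a_iy^2\equiv y_0^2\pmod{\ell^{-n}\BZ_\ell}$ is zero. Let $I\neq\varnothing$ be the set of $i$ such that $a_i=\kappa_i^{-2}$ for some $\kappa_i\in\BZ_\ell^\times$. The pairs in question are exactly $(i,\pm\kappa_iy_0)$ with $i\in I$. Therefore
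$$\sum_{i\in I}\vartheta_i(\kappa_iy_0)=0$$
for all $y_0$ outside a compact set.

By Lemma \ref{weights}, Proposition \ref{indep} applies to the simple varieties $A_i'$, the sections $\sigma_{-1}(s_i)$ and the vectors $\kappa_ie$. It gives a quasi-isogeny $A_i\to A_j$ respecting the polarisations, with $i\neq j$. We have seen that there is none.
\end{proof}

\section{Theta periods}

We now construct $J_\mu$ and compare it with central values of higher weight.

\subsection{Setup}\label{ss:weil}

Fix $K$ and $\delta$. On entire functions on $K_\BR=\BC^\Psi$, define
$$(U_ws)(z)=e^{-\pi H(z,w)-\pi H(w,w)/2}s(z+w)\qquad(w\in K).$$
Let $\CV$ be the space of functions fixed by $U_w$ for all $w$ in some lattice. The action extends to $w\in K\otimes\BA_f$ and makes $\CV=\bigotimes'_{v<\infty}\CV_v$ the smooth irreducible Heisenberg representation \cite{Mu}. The vectors fixed by $Nd\Lambda$ form $H^0(A_d,\CM)$. For $w\in K\otimes\BQ_\ell$, the operator $U_w$ is that of \S\ref{ss:ind}.

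Let $\mu$ be self-dual. Define $m=(m_\sigma)\in\BZ^\Psi$ by
$$\mu_\infty(z)=\prod_{\sigma\in\Psi}(\sigma z/|\sigma z|)^{-2m_\sigma-1},$$
and write $t^m=\prod\sigma(t)^{m_\sigma}$. We use the following facts on the Weil representation of $\mathrm U(1)$, with the splitting attached to $\mu$. See \cite{Ku} for the splitting, \cite{HKS} and \cite{Ya2} for the local theory, \cite{Ya1} for the Rallis formula, and \cite{B+} for an account treating all places. We state them in the Fock model. The archimedean vectors are then the polynomials $P$ in the $\partial_\sigma=\partial/\partial z_\sigma$, and the theta distribution is $P\otimes s\mapsto(Ps)(0)$.

\begin{itemize}
\item[(W1)] There is a unitary action $\omega_\mu=\bigotimes\omega_{\mu,v}$ of $T(\BA_f)$ on $\CV$ with $\omega_\mu(t)U_w\omega_\mu(t)^{-1}=U_{tw}$ and $\omega_{\mu\tilde\chi}=\chi\cdot\omega_\mu$. For $t\in T(\BQ)$,
$$(\omega_\mu(t)s)(z)=t^m\,s(t^{-1}z).$$

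\item[(W2)] If $v$ splits, $\CV_v$ is the Schwartz space of one factor of $K_v$. The group $T_v\simeq F_v^\times$ acts by $\phi(x)\mapsto\mu_w(t)|t|^{1/2}\phi(tx)$, where $w$ is a place above $v$.

\item[(W3)] Let $\epsilon_v(\mu,\delta)=\pm1$ be the root number of $\mu_v$ for the standard additive character composed with $x\mapsto\Tr(c\delta x)$. Here $c\in\pm2^{\BZ}$ is a constant of normalisation. The product of these signs is $\epsilon(\mu)$, and replacing $\delta$ by $a\delta$ multiplies the sign at $v$ by $\eta_v(a)$. The sign is $1$ at split places. At an archimedean place, it is $1$ exactly when $m_\sigma\geq0$. At a finite non-split place, $\dim\CV_v^{T_v}$ is $1$ if the sign is $1$, and is $0$ otherwise. If $v$ is odd and inert and $\mu_v$ is unramified, then $T_v$ fixes the vector fixed by a self-dual $\CO_{K_v}$-lattice.

\item[(W4)] If all $m_\sigma\geq0$ and $s=\otimes s_v$, then
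$$\Big|\int_{T(\BQ)\backslash T(\BA_f)}(\partial^m\omega_\mu(t)s)(0)\,dt\Big|^2
=c_0\Big(\prod_\sigma u_\sigma^{m_\sigma}m_\sigma!\Big)L(1/2,\mu)\prod_{v<\infty}\alpha_v(s_v),$$
where $c_0,u_\sigma>0$ are independent of $\mu$, and
$$\alpha_v(s_v)=\frac{L(1,\eta_v)}{L(1/2,\mu_v)}\int_{T_v}(\omega_{\mu,v}(t)s_v,s_v)\,dt.$$
\end{itemize}

Suppose that the sign is $1$ at every finite place. A \emph{test vector} $\varphi=\otimes\varphi_v$ is defined as follows. At non-split $v$, the vector $\varphi_v$ spans $\CV_v^{T_v}$. At split $v$, it is the characteristic function of a fractional ideal if $\mu_w$ is unramified, and is $\mu_w^{-1}1_{\CO_{F_v}^\times}$ otherwise.

The vector $\varphi$ is fixed by $T^\circ$. By (W2), at split $v$ the factor $\alpha_v(\varphi_v)$ is non-zero and is unchanged by unramified unitary twists. By (W3) and Tate's thesis, each $\CV_v$ has a unique $T_v$-invariant functional up to a scalar, and it is non-zero on $\varphi_v$.

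\begin{lem}\label{level}
Let $M$ be even. There is an even integer $N$, depending only on $g$ and $M$ and divisible only by primes dividing $M$, with the following property. Given $\mu\in\fX^-_{K,M}$ and a real place of $F$, there are $\delta$ and a self-dual lattice $\Lambda$ such that
\begin{itemize}
\item[(i)] $\epsilon_v(\mu,\delta)=-1$ exactly at the given place,
\item[(ii)] $\Lambda_q$ is stable under $\CO_K$ for $q\nmid M$, and
\item[(iii)] $N\Lambda$ fixes a test vector.
\end{itemize}
\end{lem}

\begin{proof}
Since $\epsilon(\mu)=-1$, class field theory and (W3) give $\delta$ satisfying (i).

Let $v\nmid M$. We show that $\varphi_v$ is fixed by a self-dual $\CO_{K_v}$-lattice. This is clear if $v$ splits. If $v$ does not split, such a lattice exists exactly when $\delta\fd_{K/\BQ}$ has even valuation. For inert $v$, this is the condition $\epsilon_v(\mu,\delta)=1$, and we conclude by (W3).

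For ramified $v$, the valuation is always even, and $T_v$ acts on the lattice vector by a character $\chi_v$. The character $\mu_v$ has conductor exponent one, so $\mu_v^4=1$. Both Kudla's splitting and the lattice splitting thus take values in the eightfold metaplectic cover, and $\chi_v^8=1$. Now $T_v$ is the product of $\{\pm1\}$ and a group of odd pro-order. If $\chi_v\neq1$, then $\tilde\chi_v$ is the unramified quadratic character. Twisting by it changes $\epsilon_v(\mu,\delta)$, because the conductor exponent is odd and the level of the additive character is even. By (W3), the characters $1$ and $\chi_v$ then cannot both occur in $\CV_v$. So $\chi_v=1$.

For $q\mid M$, there are finitely many possibilities for the algebra $K\otimes\BQ_q$ with its involution, for $\delta$ modulo norms, and for the restriction of $\mu$ to the units and the non-split factors. For each possibility, choose a test vector and a self-dual $\BZ_q$-lattice $\Lambda_q$. Some $q^a\Lambda_q$ fixes the vector, and we take the largest $a$ that occurs.
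\end{proof}

\subsection{The $p$-adic period}

Let $\tau\in\Psi$ satisfy $\tau(K)\subset\BQ_p$. Let $\Lambda_p$ be a self-dual $\CO_K\otimes\BZ_p$-lattice, and $\CV^p\subset\CV$ the subspace it fixes. Let $T(\BZ_{(p)})$ be the group of $p$-units in $T(\BQ)$.

\begin{lem}\label{measure}
There are $\Omega\in\BC_p^\times$ and a linear map $s\mapsto\mathsf m_s$ from $\CV^p$ to bounded $\BC_p$-valued measures on $\BZ_p$ such that
$$(\partial_\tau^ks)(0)=\Omega^k\int_{\BZ_p}x^k\,d\mathsf m_s\qquad(k\geq0).$$
For $\nu\in\{0,-1\}$, put $\lambda_\nu(s)=\int_{\BZ_p^\times}x^\nu d\mathsf m_s$. If $s$ is a section over $\CO$ with reduction $\bar s$, then $\lambda_\nu(s)$ is integral and reduces to $\bar\lambda_\nu(\bar s)$.
\end{lem}

\begin{proof}
Regard $s$ as a section on $K_\BR/\Lambda'$, for a sufficiently small lattice $\Lambda'$ with $\Lambda'_p=\Lambda_p$. Define $j$ as in \S\ref{ss:cm}. Apply \S\ref{ss:res} over $\CO/p^a$ for all $a$ and $n$. In the limit, \eqref{expansion} gives a bounded power series $G_s(X)=\int X^xd\mathsf m_s$ on the formal group $j(\widehat\BG_m)$. The last assertion follows.

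Over $\BC_p$, this formal group is the formal $\tau$-line, with $X=\exp(\Omega z)$ for some $\Omega$. The complex and $p$-adic trivialisations differ by a formal series $\phi(z)$ with $\phi(0)=1$. Thus the restriction of $s$ to the line is $\phi(z)G_s(\exp\Omega z)$.

Both trivialisations are functorial, so $\phi$ does not depend on $\Lambda'$. For the same reason, $\phi(\tau(t)z)=\phi(z)$ for $t\in T(\BZ_{(p)})$. Taking $t$ of infinite order gives $\phi=1$.
\end{proof}

\begin{defn}
A self-dual character $\mu$ is $\nu$-admissible for $(\delta,\tau,\Lambda_p)$ if $m_\tau=\nu$, if $m_\sigma=0$ for $\sigma\neq\tau$, and if the $p$-component of $T^\circ$ acts trivially on $\CV^p$ under $\omega_\mu$.
\end{defn}

Let $\mu$ be $\nu$-admissible. For $t\in T(\BZ_{(p)})$, the measure of $s(t^{-1}z)$ is the image of $\mathsf m_s$ under $x\mapsto\tau(t)^{-1}x$. By (W1), the functional $\lambda_\nu$ is therefore invariant under $\omega_\mu(T(\BZ_{(p)}))$. So we may define
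$$J_\mu(s)=\int_{T(\BZ_{(p)})\backslash T(\BA_f^p)}\lambda_\nu(\omega_\mu(t)s)\,dt\qquad(s\in\CV^p).$$
The integral is a finite average. If $J_\mu\neq0$, then the local signs are $1$ at all finite places. In that case $J_\mu(\varphi)\neq0$ for a test vector $\varphi\in\CV^p$, by uniqueness of the local functionals.

\subsection{Central values}

Call a sequence $(a_k)$ in $\BC_p$ \emph{regular} if there are real $c,u>0$ and an integer $k_0\geq1$ such that $|a_k|_p=cu^k$ for all large multiples $k$ of $k_0$. Products and inverses of regular sequences are regular.

Choose a character $\xi$ of $T(\BQ)\backslash T(\BA)$ with $\xi_\infty(t)=\tau(t)^{-1}$, and put $\rho=\tilde\xi$.

\begin{prop}\label{regular}
If $\mu$ is $\nu$-admissible and $J_\mu\neq0$, then the sequence $(k+\nu)!\,L(1/2,\mu\rho^k)$ is regular.
\end{prop}

\begin{proof}
Let $k>0$ be such that $\xi^k$ is trivial on $T^\circ$. The character $\mu\rho^k$ has $m_\tau=k+\nu$, and has the same test vector $\varphi$ as $\mu$. Put
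$$I_k(\varphi)=\sum_{t\in C_K}\xi(t)^k\big(\partial_\tau^{k+\nu}\omega_\mu(t)\varphi\big)(0).$$
Choose the representatives in $T(\BA_f^p)$. The numbers $\xi(t)$ are then $p$-adic units, because a power of $t$ lies in $T(\BZ_{(p)})T^\circ$. By Lemma \ref{measure}, $\Omega^{-k-\nu}I_k(\varphi)$ is arbitrarily close to $|C_K|J_\mu(\varphi)\neq0$ once $k$ is large and divisible enough. Thus $I_k(\varphi)$ is regular.

We need the same for its complex conjugate. Define an antilinear involution of $\CV$ by $s^*(z)=\ov{s(\bar z)}$. It satisfies $(U_ws)^*=U_{\bar w}s^*$. By Schur's lemma,
$$(\omega_\mu(t)s)^*=\beta(t)\,\omega_\mu(t^{-1})s^*$$
for a smooth character $\beta$ of $T(\BA_f)$. By (W1), $\beta$ is trivial on $T(\BQ)$. At a split place, the involution is a multiple of complex conjugation followed by a Fourier transform. So $\beta$ is trivial there by (W2). The Chebotarev theorem gives $\tilde\beta=1$, and hence $\beta=1$.

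It follows that $\ov{I_k(\varphi)}=I_k(\varphi^*)$. The definition of $\varphi$ shows, place by place, that $\varphi^*=c\,\omega_\mu(t_0)\varphi$ for some $c\neq0$ and $t_0\in T(\BA_f)$. Therefore $\ov{I_k(\varphi)}=c\,\xi(t_0)^{-k}I_k(\varphi)$ is regular.

Finally, (W4) gives
$$I_k(\varphi)\ov{I_k(\varphi)}=c'u_\tau^k\,(k+\nu)!\,L(1/2,\mu\rho^k)$$
with $c'\neq0$ independent of $k$.
\end{proof}

\section{Non-vanishing of Heegner points}

Here we pass from the period with $\nu=-1$ to the central derivative.

\subsection{Two formulae}

Let $\pi$ be a cuspidal representation of $\mathrm{GL}_2(\BA_F)$ of parallel weight two, with central character $\omega_\pi$ of finite order. Let $\chi$ be a finite order Hecke character over $K$ with $\omega_\pi\cdot\chi|_{\BA_F^\times}=1$ and $\epsilon(\pi\times\chi)=-1$. The local root numbers determine an incoherent quaternion algebra. Its Shimura curves parametrise the abelian variety attached to $\pi$, and give $\chi$-Heegner points on it. We use the following consequence of the Gross--Zagier formula \cite[Thm.~1.2]{YZZ}.
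\begin{itemize}
\item[(GZ)] If some $\chi$-Heegner point is non-torsion, then $L'(1/2,\pi^\sigma\times\chi^\sigma)\neq0$ for all $\sigma\in\mathrm{Aut}(\BC)$.
\end{itemize}

Embed $K$ in $\BC_p\simeq\BC$, and suppose that the induced prime $\fp$ of $F$ splits as $\fP\fP^c$. Liu--Zhang--Zhang \cite[Thms.~3.2.10 and 3.3.2]{LZZ} construct a rigid analytic function $\mathbf L$ on a space of $p$-adic Hecke characters. No condition on ramification is imposed. It has the following properties.
\begin{itemize}
\item[(L1)] Let $\chi'$ have infinity type $(z/\bar z)^k$ at the chosen embedding, with $k\geq1$, and be trivial at the other infinite places. Suppose that it has the same restriction to $\BA_F^\times$ as $\chi$, and gives the same finite local root numbers. Then
$$\mathbf L(\chi')=c\cdot\mathbf P(\chi')\,L(1/2,\pi\times\chi')\,\frac{\epsilon(1/2,\pi_\fp\otimes\chi'_{\fP^c})}{L(1/2,\pi_\fp\otimes\chi'_{\fP^c})^2},$$
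where $c\neq0$ is independent of $\chi'$, and $\mathbf P(\chi')$ is their period ratio.
\item[(L2)] If $\mathbf L(\chi)\neq0$, then some $\chi$-Heegner point has non-zero $p$-adic logarithm, and so is non-torsion.
\end{itemize}

By definition, $\mathbf P(\chi')$ is the product of a CM period, multiplicative in $\chi'$, with a normalised Petersson pairing of the $(k-1)$-st Shimura--Maass derivatives of two forms of weight two. In the discrete series of weight two, the $i$-th raising step multiplies this pairing by a fixed multiple of $i(i+1)$. Along a sequence $\chi'=\chi\rho^k$ we therefore have
\begin{equation}\label{period}
\mathbf P(\chi\rho^k)=c_1u_1^k\,(k-1)!\,k!
\end{equation}
with $c_1,u_1\neq0$, for all positive multiples $k$ of some integer.

\subsection{The criterion}

For $\mu$ self-dual of weight one, the character $\mu^{\alg}=\mu|\cdot|_K^{-1/2}$ takes algebraic values on the finite ideles. Define $\mu^\sigma$ by $(\mu^\sigma)^{\alg}=\sigma\circ\mu^{\alg}$.

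\begin{prop}\label{criterion}
Let $\mu$ be $(-1)$-admissible with $J_\mu\neq0$. Then $\mathrm{ord}_{s=1/2}L(s,\mu^\sigma)\leq1$ for all $\sigma\in\mathrm{Aut}(\BC)$.
\end{prop}

\begin{proof}
The character $\mu$ has weight one. Its CM type $\Phi$ is obtained from $\Psi$ by replacing $\tau$ with $\bar\tau$. By (W3), we have $\epsilon(\mu)=-1$.

\smallskip
\noindent\emph{An auxiliary character.} Choose $a\in F^\times$ which is negative exactly at the place below $\tau$, and is the square of a unit at $p$. Then $\Psi_{a\delta}=\Phi$, and $\mu$ is $0$-admissible for $(a\delta,\bar\tau,\Lambda_p)$.

For these data, the functional $\lambda_0$ is non-zero. This follows from Lemmas \ref{measure} and \ref{weights}, since the $\ell$-power torsion of an abelian variety is dense. So for some $s$, the function $t\mapsto\lambda_0(\omega_\mu(t)s)$ on $T(\BZ_{(p)})\backslash T(\BA_f^p)$ has a non-zero Fourier coefficient. This gives a finite order character $\chi_1$ of $T(\BQ)\backslash T(\BA)$ such that $\mu'=\mu\tilde\chi_1$ is $0$-admissible and $J_{\mu'}\neq0$. By (W3), we have $\epsilon(\mu')=1$.

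Apply Proposition \ref{regular} to $(\mu,\tau,\xi)$ and to $(\mu',\bar\tau,\xi^{-1})$. We find that
\begin{equation}\label{product}
(k-1)!\,k!\,L(1/2,\mu\rho^k)\,L(1/2,\mu'\rho^{-k})\quad\text{is regular}.
\end{equation}

\smallskip
\noindent\emph{Factorisation.} Extend $\chi_1^{-1}$ to a finite order Hecke character $\chi$ over $K$. Then $\chi/\chi^c=\mu/\mu'$, where $\chi^c(x)=\chi(\bar x)$. Let $\pi$ be the automorphic induction of $\mu\chi^{-1}$. It has parallel weight two, $\omega_\pi\cdot\chi|_{\BA_F^\times}=1$, and
$$L(s,\pi\times\chi\rho^k)=L(s,\mu\rho^k)\,L(s,\mu'\rho^{-k}).$$
In particular $\epsilon(\pi\times\chi)=-1$.

Embed $K$ by $\bar\tau$, so that $\rho$ has infinity type $z/\bar z$. For sufficiently divisible $k_0$, the character $\rho^{k_0}$ is unramified, and is trivial at the non-split finite places. So (L1) applies to $\chi\rho^k$ for positive $k\in k_0\BZ$. After enlarging $k_0$, the function $a_k=\mathbf L(\chi\rho^k)$ is $p$-adically continuous on $k_0\BZ$.

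The $\epsilon$-factor in (L1) is a geometric progression in $k$. The inverse of the local $L$-factor is a product of terms $1-c_2u_2^{k/k_0}$. Here $u_2=\rho^{k_0}(\fP^c)$ has $|u_2|_p\neq1$, in view of the infinity type of $\rho$. Both factors are thus regular. By \eqref{period} and \eqref{product}, the sequence $(a_k)$ is regular, say $|a_k|_p=cu^k$.

Fix a large $k$ for which this holds. Since $a_{k+n!}\to a_k\neq0$, we have $u=1$. Since $a_{n!}\to a_0$, we get $\mathbf L(\chi)=a_0\neq0$. By (L2) and (GZ), the product $L(s,\mu^\sigma)L(s,\mu'^\sigma)$ has a simple zero at $s=1/2$ for every $\sigma$.
\end{proof}

\section{Main results}

\subsection{Class groups}

We need two lemmas on $C_K$. The first is a version of Rohrlich's conjugacy theorem \cite{Ro1} with a bound that is uniform in $K$.

\begin{lem}\label{conjugates}
There is a bound $r_0=r_0(g,M)$ with the following property. For every generic $K$ of degree $2g$ and every $\mu\in\fX^-_{K,M}$, there is a subgroup $\Delta\subset C_K$ of order at most $r_0$ such that $\mu\tilde\chi$ is a Galois conjugate of $\mu$ for every character $\chi$ of $C_K/\Delta$.
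\end{lem}

\begin{proof}
Let $\Phi$ be the type of $\mu$, and view $K$ inside $\BC$ through an element of $\Phi$. Let $L\supset K$ be a Galois CM field, with group of roots of unity $W_L$. Let $\Delta_L\subset C_K$ consist of the classes of those $d$ whose ideal has a generator $\gamma\in L$ with $\gamma\bar\gamma=1$.

A unit of absolute value one everywhere is a root of unity. Hence the cocycle $\sigma\mapsto\sigma\gamma/\gamma$ defines an injection
\begin{equation}\label{capitulation}
\Delta_L\hookrightarrow H^1(\Gal(L/K),W_L).
\end{equation}
So $\Delta_L$ is killed by $|W_L|$, and its order is bounded in terms of $[L:\BQ]$.

For a finite idele $x$ of $K$, we claim that
\begin{equation}\label{kernel}
\mu^{\alg}(x)\in\bmu_\infty\cdot L^\times\quad\Longrightarrow\quad x/\bar x\in\Delta_L .
\end{equation}
Indeed, the hypothesis gives $\beta\in L$ which generates the ideal $\prod_{\sigma\in\Phi}\sigma(x)$ and has $\beta\bar\beta\in\BQ$. As $K$ is generic, some $\sigma_0\in\Gal(L/\BQ)$ changes $\Phi$ exactly at the chosen embedding. Take $\gamma=\beta/\sigma_0\beta$.

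The order of $\mu$ on $\widehat\CO_K^\times$ is bounded in terms of $g$ and $M$. So there is a Galois CM field $L_0\supset K$ of bounded degree which contains the values of $\mu^{\alg}$ on $K^\times\widehat\CO_K^\times\BA_{F,f}^\times$. The quotient $C'$ of the finite ideles by this subgroup is the relative class group. For $\sigma$ fixing $L_0$, the ratio $\mu^\sigma/\mu$ is a character of $C'$.

The map $C'\to C_K$, $x\mapsto x/\bar x$, has kernel killed by $2$. This follows from Hilbert's Theorem 90 and the identity $x^2=(x\bar x)(x/\bar x)$. Put $w=|W_{L_0}|$ and $b=2w^2$.

Suppose that $\mu^{\alg}(x)\in L_0(\bmu_\infty)$. By Schinzel's theorem \cite{Sc}, a radical over $L_0$ which lies in an abelian extension has its $w$-th power in $\bmu_\infty\cdot L_0^\times$. Thus \eqref{kernel} and \eqref{capitulation} give $x\in C'[b]$. By Kummer theory over $L_0(\bmu_\infty)$, every character of $C'/C'[b]$ has the form $\mu^\sigma/\mu$. The same holds for each conjugate of $\mu$ over $L_0$.

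Now put $L=L_0(\bmu_b)$ and $\Delta=\Delta_L$. Let $\chi$ be a character of $C_K/\Delta$. By \eqref{kernel}, $\tilde\chi$ is trivial on those $x\in C'[b]$ with $\mu^{\alg}(x)\in L$. Kummer theory over $L$ gives $\sigma$ with $\mu^\sigma/\mu=\tilde\chi$ on $C'[b]$. By the preceding paragraph, $\mu\tilde\chi$ is a conjugate of $\mu^\sigma$.
\end{proof}

\begin{lem}\label{small}
Fix $n$ and $r$. For all but finitely many primitive $K$ of degree $2g$, the following holds. If $d\in T(\BA_f)$ has order at most $r$ in $C_K$ and $nd$ is integral, then $d\in T^\circ$.
\end{lem}

\begin{proof}
Write $d^{r!}\in\gamma T^\circ$ with $\gamma\in T(\BQ)$. Then $\gamma$ has bounded degree and denominator, and all its conjugates have absolute value one. So it lies in a finite set. If $\gamma\neq\pm1$, it generates a CM subfield, which must be $K$. Apart from finitely many $K$, we thus have $\gamma=\pm1$ and $d\in T^\circ$.
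\end{proof}

\subsection{Non-vanishing}

We may replace $M$ by $2M$. Let $K$ be primitive and embed in $\BQ_p$ and $\BQ_\ell$, and let $\mu\in\fX^-_{K,M}$. Apply Lemma \ref{level} at the real place induced by $K\hookrightarrow\BQ_p\subset\BC$. Let $\tau\in\Psi$ be the embedding above this place. We obtain a CM datum for which $\mu$ is $(-1)$-admissible, and a test vector $\varphi\in H^0(A_1,\CM)$. The level $N$ is independent of $K$ and $\mu$. Since $-1\in T^\circ$, (W1) shows that $\varphi$ is odd.

The function
$$\Theta(t)=\lambda_{-1}(\omega_\mu(t)\varphi),\qquad t\in T(\BA_f^p),$$
factors through $C_K$. For a character $\chi$ of $C_K$, the twist $\mu\tilde\chi$ is again $(-1)$-admissible with root number $-1$, and
\begin{equation}\label{fourier}
J_{\mu\tilde\chi}(\varphi)=\frac1{|C_K|}\sum_{t\in C_K}\chi(t)\Theta(t).
\end{equation}

\begin{prop}\label{translates}
Given $r$, let $n_0$ be as in Theorem \ref{geom}, and suppose that $K$ is outside the finite set there. If $d_1,\dots,d_r\in C_K$ are $n_0$-separated, then the functions $t\mapsto\Theta(d_it)$ are linearly independent.
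\end{prop}

\begin{proof}
Represent the $d_i$ in $T(\BA_f^{p\ell})$. Suppose that $\sum c_i\Theta(d_it)=0$ for all $t$, with some $c_i\neq0$. Fix $m\in\BZ$, and put $s_i=c_i\omega_\mu(d_ih^m)\varphi$. This is an odd section of $\CM$ on $A_{d_ih^m}$.

For $n\geq1$, consider the operator
$$R_n=\sum_{y\in\ell^{-n}\BZ_\ell/\BZ_\ell}U_{yh^me}$$
on $\CV_{v_0}$. It sends the line fixed by $h^m\Lambda_{v_0}$ into the line fixed by $h^{m+n}\Lambda_{v_0}$, and it commutes with $\omega_\mu(d_i)$. Hence $\sum_i\lambda_{-1}(R_ns_i)$ is a multiple of $\sum_ic_i\Theta(d_ih^{m+n})=0$.

Multiply the $s_i$ by a common scalar so that all are sections over $\CO$ and one has non-zero reduction. The operators $U_w$ are defined over $\CO$. By Lemma \ref{measure}, the reductions satisfy \eqref{relation}. So $x_m\in\CR$ for all $m$, contrary to Theorem \ref{geom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
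Suppose that $K$ is generic and $L'(1/2,\mu)=0$. Then the order of vanishing is greater than one. Let $\Delta$ be as in Lemma \ref{conjugates}. For each character $\chi$ of $C_K/\Delta$, the character $\mu$ is a conjugate of $\mu\tilde\chi$. Hence $J_{\mu\tilde\chi}=0$ by Proposition \ref{criterion}. Fourier inversion in \eqref{fourier} gives
$$\sum_{d\in\Delta}\Theta(dt)=0\qquad(t\in C_K).$$

The order $r$ of $\Delta$ is at most $r_0$. By Lemma \ref{small}, the elements of $\Delta$ are $n_0$-separated for all but finitely many $K$. By Proposition \ref{translates}, the relation can thus hold for only finitely many $K$. None of these finite sets depends on $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
We have $h\notin T^\circ$, and $\ell h$ is integral. So Lemma \ref{small} shows that $|C_K|\to\infty$. The number of classes represented by some $d$ with $n_0d$ integral is bounded in terms of $n_0$ and $g$. For all but finitely many $K$, we can therefore choose $r$ classes which are $n_0$-separated.

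By Proposition \ref{translates}, the translates of $\Theta$ span a space of dimension at least $r$. This dimension is the number of $\chi$ for which \eqref{fourier} is non-zero. Proposition \ref{criterion} applies to each of them.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{density}]
The set $P_g(X)$ consists of the lattice points in the image of a fixed bounded semi-algebraic region under $(a_i)\mapsto(X^ia_i)$. It is therefore equidistributed modulo every fixed integer.

Consider the following three properties of $f(-x^2)$ modulo a prime $q$:
\begin{itemize}
\item[(i)] it is irreducible;
\item[(ii)] it is a product of distinct linear factors;
\item[(iii)] it is a product of $2g-2$ distinct linear factors and an irreducible quadratic.
\end{itemize}
For large $q$, each holds for a proportion of residue classes which is bounded below in terms of $g$.

Given $\varepsilon>0$, we can thus find a finite set $S$ of primes not dividing $2M$ such that, with limiting probability at least $1-\varepsilon$, each property holds at two primes of $S$. For such $f$, the algebra $K_f$ is a CM field by (i). By (iii), its Galois group contains a transposition. This must exchange two complex conjugate embeddings, since it commutes with complex conjugation. By transitivity, all such exchanges occur, and $K_f$ is generic. By (ii), the field embeds in $\BQ_p$ and $\BQ_\ell$ for two primes $p,\ell\in S$.

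Theorem \ref{main} now excludes only a finite set of fields. Each of them occurs with density zero, as one sees by applying (i) at the primes which split completely in it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
This is the usual argument of Gross--Zagier and Kolyvagin. Let $\pi$ be the automorphic induction of $\mu$. By hypothesis, $g$ is odd or $\pi$ has a supercuspidal component. So there is a CM extension $K'/F$ with $\epsilon(\pi)\epsilon(\pi\otimes\eta_{K'/F})=-1$; see \cite{Wa} for the supercuspidal case. By \cite[Thm.~B]{FH}, we may choose $K'\neq K$ with $L(1/2,\pi\otimes\eta_{K'/F})\neq0$.

The Gross--Zagier formula \cite{YZZ} gives a non-torsion Heegner point in $A_\mu(K')$. Since $\epsilon(\pi)=-1$, it lies in $A_\mu(F)\otimes\BQ$. The variety $A_\mu$ does not acquire complex multiplication over $K'$. By \cite[Thm.~3.2]{Ne}, the group $A_\mu(K')$ has rank $\dim A_\mu$, and the Tate--Shafarevich group over $K'$ is finite. The assertions over $F$ follow.
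\end{proof}

\end{document}
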